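\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{cla}{Claim}

\begin{document}

\title{A Linear Bound on the Vertex Degree Version of the\\ Erd\H{o}s Matching Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $\delta_1(H)$ for the minimum vertex degree and $\nu(H)$ for the matching number of a $k$-uniform hypergraph $H$. We prove that there is an absolute constant $C_0$ such that, for all $k\ge3$, $n\ge C_0k$ and $1\le m\le n/k$, every $n$-vertex $k$-graph with $\delta_1(H)>\binom{n-1}{k-1}-\binom{n-m}{k-1}$ has $\nu(H)\ge m$. This confirms a conjecture of Huang and Zhao except when $n/k$ is bounded. Earlier results required $n$ to be at least quadratic in $k$, or larger than an unspecified function of $k$. As a consequence, the Erd\H{o}s Matching Conjecture holds for $n\ge (k+1)(s+1)-1$ whenever the matching number $s$ exceeds an absolute constant.
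\end{abstract}

\section{Introduction}

A \emph{$k$-graph} $H$ has a finite vertex set $V(H)$ and an edge set contained in $\binom{V(H)}{k}$, the family of all $k$-subsets of $V(H)$. We write $e(H)$ for its number of edges and $H[Y]$ for the subgraph induced on $Y$. The \emph{link} of a set $Q$ of vertices is the family of sets $S$ disjoint from $Q$ for which $Q\cup S$ is an edge. The least number of edges through a vertex is denoted by $\delta_1(H)$. A \emph{matching} is a family of disjoint edges, it is \emph{perfect} if it covers $V(H)$, and $\nu(H)$ is the maximum size of a matching.

Erd\H{o}s \cite{Er} conjectured that a $k$-graph on $n\ge k(s+1)$ vertices with $\nu(H)\le s$ has at most
\[
\max\left\{\binom{k(s+1)-1}{k},\ \binom nk-\binom{n-s}{k}\right\}
\]
edges. Frankl \cite{Fr} proved this for $n\ge(2s+1)k-s$, and Frankl and Kupavskii \cite{FK} proved it for $n\ge\frac53sk-\frac23s$ and $s$ larger than an absolute constant. For fixed $k$ and $s\ge s_0(k)$, the range was extended by Cao, Liu and Zhang \cite{CLZ}, and Chi, Sun and Wang \cite{CSW} then covered all $n$.

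The vertex degree version asks when the condition
\begin{equation}\label{deg}
\delta_1(H)>\binom{n-1}{k-1}-\binom{n-m}{k-1}
\end{equation}
forces a matching of size $m$ in an $n$-vertex $k$-graph. The right side cannot be lowered, as is shown by the $k$-sets that meet a fixed set of $m-1$ vertices. Bollob\'as, Daykin and Erd\H{o}s \cite{BDE} showed that (\ref{deg}) suffices for $n>2k^3(m+1)$. Huang and Zhao \cite{HZ} showed that it suffices for $n\ge3k^2m$, and for $m=2$ and $n>2k$. They made the following conjecture.

\begin{conjecture}[Huang and Zhao, \cite{HZ}]\label{conj}
If $n>km$, then every $n$-vertex $k$-graph $H$ satisfying $(\ref{deg})$ has $\nu(H)\ge m$.
\end{conjecture}

Kupavskii \cite{Ku} verified the case $n\ge2k^2$, $k\ge3(m-1)$. Much more is known when $k$ is fixed and $n$ is large. K\"uhn, Osthus and Treglown \cite{KOT} settled $k=3$. Guo, Lu and Jiang \cite{GLJ} proved the conjecture for $m\le(\frac{k}{2(k-1)}-\beta)\frac nk$ and $n\ge n_0(\beta,k)$. Recently, for $n\ge n_0(k)$, Han, Lu, Wang and Yuan \cite{HLWY} found the exact degree thresholds for perfect matchings, and Guo, Kan, Lu and Yuan \cite{GKLY} found the sharp Ore-type condition for matchings of every size. Their work disposes of Conjecture \ref{conj} for $n\ge n_0(k)$ (see Section \ref{sec:proof}), with $n_0(k)$ unspecified. As far as we know, for $m\ge3$ all earlier explicit ranges require $n$ to be at least quadratic in $k$.

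We show that a linear bound is enough, for all $m$ at once.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $k\ge3$, $n\ge C_0k$ and $1\le m\le n/k$. If an $n$-vertex $k$-graph $H$ satisfies $(\ref{deg})$, then $\nu(H)\ge m$.
\end{theorem}

Thus Conjecture \ref{conj} holds for every $k$ when $m\ge C_0$, and for every $k$ and $m$ when $n\ge C_0km$. Perfect matchings are included. We also obtain the following improvement of the range in \cite{FK}. In contrast to \cite{CLZ,CSW}, the lower bound on $s$ does not depend on $k$.

\begin{corollary}\label{emc}
Let $k\ge2$, $s\ge C_0$ and $n\ge(k+1)(s+1)-1$. Every $n$-vertex $k$-graph $G$ with $\nu(G)\le s$ has at most $\binom nk-\binom{n-s}{k}$ edges.
\end{corollary}

We do not compute $C_0$, and we do not settle Conjecture \ref{conj} for $km<n<C_0k$. By the proof of Corollary \ref{emc}, the full conjecture would imply that of Erd\H{o}s for all $s$ and $n\ge(k+1)(s+1)$.

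For $f:\binom Vk\to\mathbb R$ and $Q\subseteq Y\subseteq V$, let $\mu_Y(f)$ be the average of $f$ on $\binom Yk$, and let $\mu_Y(f|Q)$ be its average on the members of $\binom Yk$ containing $Q$. We drop the subscript when $Y=V$, and identify a $k$-graph with the indicator function of its edge set. So $\mu(H)$ is the \emph{density} of $H$, and we call $\mu(H|v)$ the \emph{relative degree} of $v$. An $n$-vertex $k$-graph is \emph{$\eps$-extremal} if at least $(1-\eps)n/k$ vertices have relative degree at least $1-\eps$. As in \cite{RRS,GLJ}, we treat extremal and non-extremal $k$-graphs separately.

\begin{lemma}\label{nonext}
For every $0<\eps<1/100$ there is $\eta>0$ such that the following holds for $k\ge1/\eta$ and $n\ge k/\eta$. Let $H$ be an $n$-vertex $k$-graph such that
\begin{itemize}
\item[(a)] $H$ is not $\eps$-extremal and all relative degrees are at least $1-1/e-\eta$, or
\item[(b)] all relative degrees are at least $3/4$.
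\end{itemize}
Then $\nu(H)=\lfloor n/k\rfloor$.
\end{lemma}

\begin{lemma}\label{ext}
There are absolute constants $0<\eps<1/100$ and $k_1$ such that the following holds for $k,m\ge k_1$ and $km\le n<k(m+1)$. Every $\eps$-extremal $n$-vertex $k$-graph $H$ satisfying $(\ref{deg})$ has $\nu(H)\ge m$.
\end{lemma}

The difficulty is that $k$ may be arbitrarily large compared with $n/k$. Then two random $k$-sets almost surely meet, there are too many vertices for a union bound, and the usual absorbers, which have about $k^2$ vertices, do not fit. In Section \ref{sec:random} we show that a random subset nevertheless inherits all relative degrees. In Section \ref{sec:frac} we prove a stability result for fractional matchings that is uniform in $k$. In Section \ref{sec:near} we prove Lemma \ref{nonext} by removing edges one at a time, each sampled from a perfect fractional matching. This makes the first-order error of each step vanish, so the process can run until only $O(k)$ vertices remain. Lemma \ref{ext} is proved in Section \ref{sec:ext}.

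Finally we fix some conventions. Random sets are uniformly distributed unless stated otherwise. The letters $c$ and $C$ denote positive absolute constants that may change from line to line, and $x\ll y$ means that $x$ is small enough in terms of $y$. For weights $z$ on vertices, $z(A)=\sum_{v\in A}z(v)$. We use freely that Chernoff, Bennett and even moment bounds for independent samples remain valid for sampling without replacement \cite[Theorem 4]{Ho}.

\section{Random Subsets}\label{sec:random}

Let $|V|=n$ and $0<a<n$. Give the functions on $\binom Va$ the inner product $\langle f,g\rangle=\mu(fg)$. Every such function has an orthogonal decomposition $f=f_0+f_1+\cdots$ into eigenspaces of the Johnson scheme, where $f_j$ lies in the span of the products
$\chi(A)=\prod_{i=1}^j(\mathbf 1_{u_i\in A}-\mathbf 1_{v_i\in A})$
with $u_1,v_1,\dots,u_j,v_j$ distinct (see \cite{Fi}). We have $f_0=\mu(f)$, and with $\ell(v)=\mu(f|v)-\mu(f)$ a direct computation gives
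\begin{equation}\label{level1}
f_1(A)=\frac{n-1}{n-a}\,\ell(A),\qquad \frac an\sum_{v\in V}\ell(v)^2\le\|f_1\|_2^2\le\mathrm{Var}(f).
\end{equation}
The next lemma is standard.

\begin{lemma}\label{spectral}
Let $a+b\le n$ and $\rho^2=\frac{ab}{(n-a)(n-b)}$. For a function $g$ on $\binom Vb$, define $\mathcal Tg$ on $\binom Va$ by $\mathcal Tg(A)=\mu_{V\setminus A}(g)$. Then $(\mathcal Tg)_j=\mathcal Tg_j$ and $\|\mathcal Tg_j\|_2\le\rho^j\|g_j\|_2$.
\end{lemma}

\pf For a product $\chi$ as above, $\mathcal T\chi(A)=0$ by symmetry unless $A$ contains exactly one vertex of each pair $u_i,v_i$. Hence $\mathcal T\chi=(-1)^j\chi\prod_{i<j}\frac{b-i}{n-a-i}$. The adjoint of $\mathcal T$ is the same operator with $a$ and $b$ exchanged, so $\mathcal T^*\mathcal T$ multiplies $\chi$ by a number in $[0,\rho^{2j}]$. \qed

The important feature of the following lemma is that its bounds depend only on $y/k$. A concentration inequality related to part (i) appears in \cite{FK}.

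\begin{lemma}\label{sample}
Let $k\ge2$, $f:\binom Vk\to[0,1]$ and $0<\gamma\le1$. Let $Y$ be a random $y$-subset of $V$, where $L=\lfloor y/k\rfloor\ge1$. Then
\begin{itemize}
\item[(i)] $\PP(|\mu_Y(f)-\mu(f)|>\gamma)\le2e^{-2\gamma^2L}$, and this also holds for $k=1$;
\item[(ii)] $\PP\big(|\mu_Y(f|v)-\mu(f|v)|>\gamma\text{ for some }v\in Y\big)\le C\gamma^{-4}e^{-c\gamma^2L}$.
\end{itemize}
\end{lemma}

\pf Choose independent random $k$-sets $A_1,\dots,A_L$, and let $Y$ be a random $y$-set containing their union. By symmetry $Y$ is uniform, and given $Y$ each $A_i$ is uniform in $\binom Yk$. Thus $\mu_Y(f)=\E[\frac1L\sum_if(A_i)\mid Y]$. By Jensen's inequality, the exponential moments of $\mu_Y(f)$ are at most those of $\frac1L\sum_if(A_i)$. Hoeffding's bound on the latter gives (i).

For (ii) we may assume that $\gamma^2L$ is large. For $v\in Z\subseteq V$ with $|Z|\ge2k$, put $\Delta_Z(v)=\mu_Z(f|v)-\mu_{Z\setminus\{v\}}(f)$. Then $\mu_Z(f|v)-\mu_Z(f)=(1-k/|Z|)\Delta_Z(v)$, so by (\ref{level1}),
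\begin{equation}\label{few}
|\{v\in Z:|\Delta_Z(v)|>x\}|\le\frac{|Z|}{kx^2}\qquad(x>0).
\end{equation}
Let $I=\{v:|\Delta_V(v)|>\gamma/8\}$. Each vertex lies in $Y$ with probability $y/n$. By (\ref{few}) and (i), applied to links, the probability that the event in (ii) occurs for some $v\in I$ is at most $CL\gamma^{-2}e^{-2\gamma^2L}$.

For $v\notin I$, let $q_v$ be the probability that a random $\lceil y/2\rceil$-set $Z$ containing $v$ has $|\Delta_Z(v)|>\gamma/4$. Applying (i) to both terms of $\Delta_Z(v)$ gives $q_v\le4e^{-c\gamma^2L}$, while (\ref{few}) gives $\sum_vq_v\le16n/(k\gamma^2)$. Take two independent copies $Z_1,Z_2$ of $Z$, and a random $y$-set $Y\supseteq Z_1\cup Z_2$. Then $Y$ is uniform among the $y$-sets containing $v$, and given $Y$ each $Z_i$ is uniform among the $\lceil y/2\rceil$-subsets of $Y$ containing $v$. If $|\Delta_Y(v)|>\gamma/2$, then by (i) each $Z_i$ satisfies $|\Delta_{Z_i}(v)|>\gamma/4$ with conditional probability at least $3/4$, so both do with conditional probability at least $1/2$. Hence
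\[
\PP\big(|\Delta_Y(v)|>\gamma/2\text{ for some }v\in Y\setminus I\big)\le\frac yn\sum_{v\notin I}2q_v^2\le CL\gamma^{-2}e^{-c\gamma^2L}.
\]
If this event fails and $|\mu_Y(f)-\mu(f)|\le\gamma/4$, then every $v\in Y\setminus I$ has $|\mu_Y(f|v)-\mu(f|v)|\le\gamma/2+\gamma/4+\gamma/8$. Adding the three error probabilities and decreasing $c$ proves (ii). \qed

\section{Fractional Matching}\label{sec:frac}

A \emph{perfect fractional matching} of $H$ assigns nonnegative weights to the edges so that the total weight at each vertex is $1$. The connection between such weightings and tail inequalities comes from \cite{AFHRRS}; see also \cite{FJ}. We use the following theorem, conjectured by Gaffke. Throughout this section the $E_i$, whatever their indices, are independent exponential random variables with mean $1$.

\begin{theorem}[Vlassis and Thomas, \cite{VT}]\label{gaffke}
For $x\in[0,\infty)^r$ let $K(x)=\PP(\sum_{i=1}^rx_iE_i\le\sum_{i=0}^rE_i)$. If $X_1,\dots,X_r$ are independent nonnegative random variables with means at most $1$, then $\PP(K(X_1,\dots,X_r)\le\alpha)\le\alpha$ for all $\alpha\in[0,1]$.
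\end{theorem}

Combining Theorem \ref{gaffke} with Gr\"unbaum's inequality is the idea behind the recent proofs of Feige's conjecture \cite{FHWYZZ,NW}. For fixed $k$, stability follows from the equality case of the resulting tail bound \cite{CLZ,GKLY}. We need a version that is uniform in $k$.

We recall some facts from \cite[Section 5]{LV}. A nonzero linear combination $Y$ of the $E_i$ has a log-concave density. A log-concave variable with variance $1$ has density at most $1$, has uniformly exponential tails about its mean, and satisfies Gr\"unbaum's inequality $\PP(Y\ge\E Y)\ge1/e$. The function $-\log\PP(Y>x)$ is convex.

\begin{lemma}\label{slice}
Let $2\le r\le|U|$ and $g>0$, and let $z:U\to[-g,\infty)$ satisfy $z(U)\le0$. For $S\in\binom Ur$ put $K(S)=\PP(\sum_{v\in S}z(v)E_v\le gE_0)$. For every $\alpha\in[0,1]$, the sets $S$ with $K(S)\le\alpha$ have density at most $\alpha+4(r/|U|)^{1/6}$.
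\end{lemma}

\pf Put $p=r/|U|$. Choose $u_1,\dots,u_r\in U$ independently at random, and let $S$ be a random $r$-set containing them. Then $S$ is uniform. Given $S$, the multiplicities $c_v=|\{i:u_i=v\}|$, $v\in S$, are exchangeable and sum to $r$. Counting pairs $i\ne j$ with $u_i=u_j$ shows that $\E(c_v-1)^2=(r-1)/|U|$. Define
\[
Y=\sum_{v\in S}z(v)E_{v,1}-gE_0,\qquad Y'=\sum_{v\in S}z(v)\sum_{i=1}^{c_v}E_{v,i}-gE_0 .
\]
Given $S$, we have
\[
\E(Y'-Y)^2=\sum_{v\in S}z(v)^2\,\E|c_v-1|+\E\Big(\sum_{v\in S}z(v)(c_v-1)\Big)^2\le2p\sum_{v\in S}z(v)^2\le2p\,\mathrm{Var}(Y),
\]
since $\E[(c_u-1)(c_v-1)]=-1/|U|$ for $u\ne v$. If $Y$ and $Y'$ have different signs, then $|Y|\le p^{1/3}\mathrm{Var}(Y)^{1/2}$ or $|Y'-Y|>p^{1/3}\mathrm{Var}(Y)^{1/2}$. Each of these events has probability at most $2p^{1/3}$. So $K'=\PP(Y'\le0\mid u_1,\dots,u_r)$ satisfies $\E|K'-K(S)|\le4p^{1/3}$. Now $K'$ is the statistic of Theorem \ref{gaffke} for $X_i=1+z(u_i)/g$. Therefore
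\[
\PP(K(S)\le\alpha)\le\PP(K'\le\alpha+2p^{1/6})+2p^{1/6}\le\alpha+4p^{1/6}.
\]
\qed

\begin{lemma}\label{expo}
For every $0<\delta<1$ there is $\kappa(\delta)>0$ with the following property. Let $Y=\sum_ic_iE_i$ be a nonzero finite sum with $c_1=\max_ic_i$, and suppose that $\PP(Y\ge\E Y)\le1/e+\kappa(\delta)$. Then $c_1>0$, and with $\sigma^2=\sum_{i\ge2}c_i^2/c_1^2$ we have
\[
\PP(Y\ge\E Y-xc_1)\ge e^{x-1}(1+\sigma^2/4)\qquad\text{for }0\le x\le1-\delta .
\]
\end{lemma}

\pf Scale so that $\sum c_i^2=1$. We first show that $c_1\to1$ along any sequence with $\PP(Y\ge\E Y)\to1/e$. By the facts above, $Y-\E Y$ converges along a subsequence, together with its moments, to a log-concave variable $Z$ with mean $0$, variance $1$ and $\PP(Z>0)=1/e$. The function $\phi(x)=-\log\PP(Z>x)$ is convex, and $\phi(Z)$ is distributed as $E_1$. Since $\phi(\E Z)=1=\E\phi(Z)$, equality holds in Jensen's inequality. Thus $\phi(Z)$ is an affine function of $Z$, and $Z$ is distributed as $E_1-1$. Comparing third moments gives $\sum c_i^3\to1$, whence $c_1\to1$.

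So we may assume that $c_1>0$ and $\sigma\ll\delta$. The variable $R=\sum_{i\ge2}c_i(E_i-1)/c_1$ has $\E R=0$, $\E R^2=\sigma^2$ and $\E R^4\le9\sigma^4$. There is a constant $C_\delta$ such that $\min\{e^\delta,e^t\}\ge1+t+t^2/2-C_\delta|t|^3$ for all real $t$. Hence
\[
\PP(Y\ge\E Y-xc_1)=\E\min\{1,e^{x-1+R}\}\ge e^{x-1}\E\min\{e^\delta,e^R\}\ge e^{x-1}(1+\sigma^2/2-6C_\delta\sigma^3),
\]
which is at least $e^{x-1}(1+\sigma^2/4)$. \qed

\begin{lemma}\label{stability}
For every $\eps>0$ there is $\eta>0$ such that the following holds for $k\ge1/\eta$ and $n\ge k/\eta$. If an $n$-vertex $k$-graph $H$ has all relative degrees at least $1-1/e-\eta$ and has no perfect fractional matching, then $H$ is $\eps$-extremal and some vertex has relative degree less than $2/3$.
\end{lemma}

\pf Take a sequence of $k$-graphs satisfying the hypotheses with $\eta\to0$. We show that both conclusions hold for all late terms. Limits and $o(1)$ refer to this sequence, with the parameters $\theta,\xi,\delta,\Delta$ below fixed, and all estimates are meant for late terms.

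By Farkas' lemma there is $y:V\to\mathbb R$ with $y(V)=0$ and $y(A)>0$ for every edge $A$. List the vertices in order of decreasing $y$. Let $v_0$ be the last one, let $g=-y(v_0)>0$, and let $\mathcal L$ be the link of $v_0$. For $0\le\theta<1$, let $W_\theta$ consist of the first $\lceil\theta n/k\rceil$ vertices, and put
\[
U_\theta=V\setminus W_\theta,\qquad D_\theta=k\,y(W_\theta)/|U_\theta|\ge0,\qquad\lambda_\theta=\min_{W_\theta}y\quad(\theta>0).
\]
A random set of size $k-1$ or $k$ avoids $W_\theta$ with probability $e^{-\theta}+o(1)$. So $\mathcal L$ has density at least $1-e^{\theta-1}-o(1)>0$ in $\binom{U_\theta}{k-1}$. In particular $U_\theta$ contains an edge, so $\lambda_\theta>0$ and $D_\theta\ge\theta\lambda_\theta$ for $\theta>0$.

The function $z=y+D_\theta/k$ on $U_\theta$ is nonzero, has sum zero, and takes its minimum at $v_0$. For $S\in\mathcal L$ with $S\subseteq U_\theta$, put
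\[
Z_S=\sum_{v\in S\cup\{v_0\}}z(v)E_v,\qquad\text{so that}\quad\E Z_S>D_\theta .
\]
Apply Lemma \ref{slice} to $z$, with $r=k-1$ and with $-z(v_0)$ in place of $g$, so that $K(S)=\PP(Z_S\le0)$. For $\theta=0$, Gr\"unbaum's inequality gives $K(S)\le1-1/e$ on $\mathcal L$. Hence $\mu(H|v_0)\le1-1/e+o(1)<2/3$, which is the second conclusion.

For $\theta>0$ and small $\xi>0$, take $\alpha=1-e^{\theta-1}-\xi$ in Lemma \ref{slice}. It follows that the family
\[
\mathcal S(\theta,\xi)=\{S\in\mathcal L:\ S\subseteq U_\theta,\ \PP(Z_S\ge0)\le e^{\theta-1}+\xi\}
\]
has density at least $\xi-o(1)$ in $\binom{U_\theta}{k-1}$, and so at least $\xi/3$ in $\binom V{k-1}$.

\begin{cla}\label{c1}
Let $0<\theta\le1-2\delta$ and $\xi\le\delta/3$. Suppose that $S\in\mathcal S(\theta,\xi)$ satisfies $\PP(Z_S\ge\E Z_S)\le1/e+\kappa(\delta)$, and define $c_1,\sigma$ for $Z_S$ as in Lemma \ref{expo}. Then
\[
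c_1\le(1+2/k)\lambda_\theta\qquad\text{and}\qquad\E Z_S/c_1+\log(1+\sigma^2/4)\le\theta+e\xi .
\]
\end{cla}

\pf Let $x=\min\{\E Z_S/c_1,1-\delta\}$. Lemma \ref{expo} gives
$e^{x-1}(1+\sigma^2/4)\le\PP(Z_S\ge0)\le e^{\theta-1+e\xi}$.
As $\theta+e\xi<1-\delta$, we have $x=\E Z_S/c_1$, and the second inequality follows. Also $D_\theta<\E Z_S<c_1\le\lambda_\theta+D_\theta/k$, which gives the first. \qed

Fix an absolute constant $0<\theta_0\le1/2$ with $e^{\theta_0-1}<1/e+\kappa(1/4)$, and scale $y$ so that $\lambda_{\theta_0}=1$.

\begin{cla}\label{c2}
For every small $\xi>0$ there is $\tau=O(\sqrt\xi)$ such that $g\le\tau$ and the truncation $y'=y\mathbf 1_{y\le\tau}$ satisfies
\[
s^2:=\E\sum_{v\in S}y'(v)^2=O(\xi\log(1/\xi)),\qquad\E\,y'(S)\ge-1-2\xi^{1/5},
\]
where $S$ is a random $(k-1)$-subset of $V$.
\end{cla}

\pf For small $\xi$, Claim \ref{c1} applies with $\delta=1/4$ to every $S\in\mathcal S(\theta_0,\xi)$, because $\E Z_S>0$. It gives
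$\theta_0\le D_{\theta_0}<\E Z_S\le(\theta_0+e\xi)c_1$ and $c_1\le1+o(1)$.
Hence $c_1=1+O(\xi)$, both $D_{\theta_0}$ and $\E Z_S$ equal $\theta_0+O(\xi)$, and $\sigma^2=O(\xi)$. Recall that $y=z-D_{\theta_0}/k$ and $k\to\infty$. So one vertex of $S$ has $y$-weight $1+O(\xi)$, while the other $y$-weights on $S\cup\{v_0\}$ have sum $-1+O(\xi)$ and sum of squares at most $\tau^2$, for a suitable $\tau=C\sqrt\xi$. In particular $g\le\tau$, so $|y'|\le\tau$ on $V$.

Thus, with probability at least $\xi/3$, a random $S$ satisfies both $\sum_{v\in S}y'(v)^2\le\tau^2$ and $y'(S)\ge-1-O(\xi)$. By the Chernoff bound, the first event has probability at most $\exp(1-s^2/(2\tau^2))$. This gives the bound on $s^2$. The fourth central moment of $y'(S)$ is then $O(s^4+\tau^2s^2)=O(\xi^2\log^2(1/\xi))$. So $y'(S)$ deviates from its mean by more than $\xi^{1/5}$ with probability less than $\xi/3$, and the bound on $\E\,y'(S)$ follows. \qed

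For $S\in\binom V{k-1}$ let $Y_S=\sum_{v\in S}y(v)E_v-gE_0$. Replacing $y$ by $y'$ can only decrease $Y_S$. For random $S$, the resulting variable has mean at least $-1-3\xi^{1/5}$ and variance at most $2s^2+g^2$. Since $\xi$ is arbitrarily small, Chebyshev's inequality gives
\begin{equation}\label{floor}
\PP(Y_S\le-1-\Delta)=o(1)\quad\text{for every fixed }\Delta>0,
\end{equation}
where the probability is over both $S$ and the exponential variables.

\begin{cla}\label{c3}
$\lambda_\theta\to1$ for every fixed $\theta\in[\theta_0,1)$.
\end{cla}

\pf Fix $0<\Delta\ll\delta\ll1$ and $\theta_0<\theta\le1-2\delta$. By induction in steps of length $\Delta$, we may assume that $\lambda_{\theta'}\to1$ for $\theta'=\max\{\theta_0,\theta-\Delta\}$. Then $D_\theta\ge\theta-\Delta-o(1)$.

Let $0<\xi\le\Delta$. By (\ref{floor}), some $S\in\mathcal S(\theta,\xi)$ has $\PP(Y_S\le-1-\Delta)\le\Delta$. Now $Z_S$ is $Y_S$ plus $D_\theta$ times an average of $k$ exponential variables, so $\PP(Z_S\le\theta-1-3\Delta)\le2\Delta$. The convex function $\phi(x)=-\log\PP(Z_S>x)$ therefore satisfies
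\[
\phi(\theta-1-3\Delta)\le3\Delta,\qquad\phi(0)\ge1-\theta-3\Delta .
\]
So its slope on $[0,\infty)$ is at least $1-O(\Delta/\delta)$. As $\E Z_S\ge\theta-2\Delta$, we get $\phi(\E Z_S)\ge1-O(\Delta/\delta)$. Hence Claim \ref{c1} applies to $S$, and gives $D_\theta\le(\theta+e\xi)(1+2/k)\lambda_\theta$. Since $\xi$ is arbitrarily small and $\lambda_\theta\le1$, we have $D_\theta\le\theta\lambda_\theta+o(1)$. On the other hand $y\ge1$ on $W_{\theta_0}$, so $D_\theta\ge\theta_0+(\theta-\theta_0)\lambda_\theta-o(1)$. Thus $\lambda_\theta\to1$. \qed

Finally, fix $\theta$ close to $1$, put $W=W_\theta$, and let $A$ be a random $k$-set. Let $y''=y-y'\ge0$. By Claim \ref{c2} we have $\E\,y''(A)=-\E\,y'(A)\le1+3\xi^{1/5}$, and by Claim \ref{c3} the vertices of $W$ contribute at least $\theta-o(1)$ to $\E\,y''(A)$. Therefore
\[
\E\,y'(A)\le-\theta+o(1),\qquad\E\,y''(A\setminus W)\le1-\theta+3\xi^{1/5}+o(1).
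\]
An edge $A$ disjoint from $W$ has $y'(A)\ge-1/2$ or $y''(A\setminus W)\ge1/2$. Applying the inequalities of Chebyshev and Markov and letting $\xi\to0$, we obtain $\PP(A\in H,\ A\cap W=\emptyset)\le2(1-\theta)+o(1)$.

Since $\PP(A\notin H)\le1/e+o(1)$ and $\PP(A\cap W=\emptyset)\ge1/e$, it follows that $\PP(A\notin H,\ A\cap W\ne\emptyset)\le2(1-\theta)+o(1)$. As $\E|A\cap W|^2\le2$, the Cauchy--Schwarz inequality gives
\[
\frac kn\sum_{w\in W}(1-\mu(H|w))=\E\big[|A\cap W|\mathbf 1_{A\notin H}\big]\le3\sqrt{1-\theta}.
\]
So at least $(\theta-3\sqrt{1-\theta}/\eps)n/k$ vertices have relative degree at least $1-\eps$. For $\theta$ close enough to $1$, this shows that $H$ is $\eps$-extremal. \qed

\section{Near Perfect Matching}\label{sec:near}

In this section $H$ is a $k$-graph on an $n$-set $V$, and $W\subseteq V$ is a fixed set of at most $n/k$ vertices. Put $\omega(Y)=k|W\cap Y|/|Y|$. For $Y\subseteq Z\subseteq V$, we say that $Y$ is \emph{$\gamma$-close} to $Z$ if
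\[
\omega(Y)\le\omega(Z)+\gamma\qquad\text{and}\qquad|\mu_Y(H|v)-\mu_Z(H|v)|\le\gamma\ \text{ for all }v\in Y.
\]
Errors add along chains of subsets. If $\omega(Z)\le2$ and $y\ge k$, then by Lemma \ref{sample} and the Chernoff bound, a random $y$-subset $Y$ of $Z$ satisfies
\begin{equation}\label{close}
\PP(Y\text{ is not $\gamma$-close to }Z)\le C\gamma^{-4}e^{-c\gamma^2y/k}.
\end{equation}

We start with an absorbing lemma in the sense of \cite{RRS}. The absorber is modelled on that of H\`an, Person and Schacht \cite{HPS}, with single vertices replaced by a bounded number of blocks. It absorbs most $k$-sets, but not all.

\begin{lemma}\label{absorb}
Let $t_0\ge1$ and $0<\beta<1/2$, and let $k$ and $n/k$ be large in terms of $t_0$ and $\beta$. Suppose that all relative degrees of $H$ are at least $0.6$. Then there are a set $X$ of at most $n/2$ vertices and a family $\mathcal A$ of density at most $\beta$ in $\binom{V\setminus X}k$ with the following properties. The set $V\setminus X$ is $\beta$-close to $V$, and $H[X\cup T_1\cup\dots\cup T_{t_0}]$ has a perfect matching for all disjoint $T_1,\dots,T_{t_0}\in\binom{V\setminus X}k\setminus\mathcal A$.
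\end{lemma}

\pf Choose integers $J,R$ with $1/R\ll1/J\ll\beta,1/t_0$. Here $o(1)$ denotes a quantity that tends to $0$ as $n/k\to\infty$, uniformly in $k\ge J$ and $H$. Write $k=k_1+\dots+k_J$ with $1\le k_i\le2k/J$. Call a set $Q$ \emph{rich} if $\mu(H|Q)\ge0.55$.

\begin{cla}\label{c4}
A random set $Q$ of size $q\le2k/J$ fails to be rich with probability $O(J^{-1.02})$.
\end{cla}

\pf Let $F(Q)=\mu(H|Q)$, $\alpha=\mu(H)\in[0.6,1]$ and $\ell(v)=\mu(H|v)-\alpha$. We have $F=\mathcal Tg$ for the function $g(B)=H(V\setminus B)$ on $(n-k)$-sets, and $\rho^2\le q/k\le2/J$ in Lemma \ref{spectral}. Thus $|F-F_0-F_1|>0.02$ with probability $O(J^{-2})$. By (\ref{level1}), any other set that is not rich has $-\ell(Q)\ge x:=\alpha-0.58$. The terms $-\ell(v)$ have mean zero and are at most $b:=\alpha-0.59\ge0.01$, and $\frac qn\sum_v\ell(v)^2\le2/J$. By Bennett's inequality,
$\PP(-\ell(Q)\ge x)\le(2e/(Jbx))^{x/b}$.
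As $x/b\ge1.02$, the claim follows. \qed

A \emph{split set} is a $k$-set with an ordered partition $(Q_1,\dots,Q_J)$, $|Q_i|=k_i$. It is \emph{rich} if all its parts are. By Claim \ref{c4}, a random split set is rich with probability at least $1-\beta/10$.

A \emph{gadget} is a split set $(Q'_1,\dots,Q'_J)$ together with sets $S_1,\dots,S_J$, where $|S_i|=k-k_i$ and all $2J$ sets are disjoint. It is \emph{proper} if $Q_1'\cup\dots\cup Q_J'$ and all the sets $Q'_i\cup S_i$ are edges. A proper gadget \emph{absorbs} a split set $(Q_1,\dots,Q_J)$ disjoint from it if all the sets $Q_i\cup S_i$ are edges. In this case both the gadget and its union with the split set have perfect matchings. Let $\pi$ be the probability that a random gadget is proper.

Choose a split set $T=(Q_1,\dots,Q_J)$ and gadgets $G_1,\dots,G_R$ at random, all disjoint, revealing their parts in the order listed. At each point, the unused vertices form a random set of size at least $n/2$. Given any one revealed part $Q$, they form a random subset of $V\setminus Q$. Lemma \ref{sample}(i), applied after averaging over ordered partitions where necessary, shows that with probability $1-o(1)$ the following hold among the unused vertices at every point.
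\begin{itemize}
\item Proper gadgets have density $\pi+o(1)$.
\item Rich split sets that are edges have density at least $1/2$.
\item The link of each revealed part $Q_i$ or $Q_i'$ has its original density up to $o(1)$.
\end{itemize}
When $Q_i$ and $Q_i'$ are rich, the last statement shows that their common link has density at least $0.1-o(1)$. So, outside an event of probability $o(1)$, the following is true given $T,G_1,\dots,G_{l-1}$. The gadget $G_l$ is proper with probability $\pi+o(1)$, and if $T$ is rich then $G_l$ absorbs $T$ with probability at least $p:=20^{-J}/4$. In particular $\pi\ge p/2$.

Let $\mathcal P$ be the event that all gadgets are proper. Then $\PP(\mathcal P)=\pi^R+o(1)$, and the probability that $\mathcal P$ holds and fewer than $t_0$ gadgets absorb $T$ is at most
\[
\big(\beta/10+R^{t_0}(1-p)^{R-t_0}\big)\pi^R+o(1)\le(\beta/4)\PP(\mathcal P).
\]
Let $X$ be the union of the gadgets. Let $\mathcal A$ consist of the $k$-subsets of $V\setminus X$ that have no splitting absorbed by $t_0$ gadgets. Given $\mathcal P$, the density of $\mathcal A$ is at most $\beta$ with probability at least $3/4$, and by (\ref{close}) the set $V\setminus X$ is $\beta$-close to $V$ with probability $1-o(1)$. Fix an outcome with both properties. Any $t_0$ disjoint sets outside $\mathcal A$ can be assigned greedily to distinct gadgets that absorb them. \qed

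\noindent\textbf{Proof of Lemma \ref{nonext}.}
In case (a) let $W$ be the set of vertices of relative degree at least $1-\eps$, and in case (b) let $W=\emptyset$. Let $\eta_0$ be given by Lemma \ref{stability} for $\eps/2$, and put $\sigma=\min\{\eta_0,\eps\}/4$. Choose $\eta\ll1/t_0\ll\sigma$.

\begin{cla}\label{c5}
If $Y$ is $\sigma$-close to $V$ and $|Y|\ge kt_0$, then there is $h:\binom Yk\to[0,1/\sigma]$, supported on edges of $H$, with $\mu_Y(h|v)=1$ for all $v\in Y$.
\end{cla}

\pf Among the functions $g:\binom Yk\to[0,1]$ supported on edges for which $\mu_Y(g|v)$ does not depend on $v$, choose one with $\mu_Y(g)$ maximum. If $\mu_Y(g)\ge\sigma$, take $h=g/\mu_Y(g)$. Otherwise let $H'$ consist of the edges of $H[Y]$ with $g<1$. Its relative degrees are at least $\mu_Y(H|v)-\sigma\ge1-1/e-3\sigma$. In case (b) they exceed $2/3$. In case (a), every vertex of relative degree at least $1-\eps/2$ in $H'$ lies in $W$, and $\omega(Y)<1-\eps/2$, so $H'$ is not $\eps/2$-extremal. By Lemma \ref{stability}, $H'$ has a perfect fractional matching. Adding a small multiple of it to $g$ contradicts maximality. \qed

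Take $X$ and $\mathcal A$ from Lemma \ref{absorb} with $\beta=t_0^{-2}$. We define a random decreasing sequence of sets $V_t$ with $\lfloor|V_t|/k\rfloor=t$, beginning with $V\setminus X$ and ending at $t=t_0$. Given a set $V_t$ that is $\sigma$-close to $V$, take $h$ from Claim \ref{c5}, sample an edge $A$ with probability proportional to $h(A)$, and put $V_{t-1}=V_t\setminus A$. The process may be stopped early by a rule given below. For the purpose of taking expectations, the current set is then kept unchanged.

Let $\mathcal B$ be any family of $y$-sets, where $y\le kt/2$, and let $b=\mu_{V_t}(\mathcal B)$. By (\ref{level1}) we have $h_1=0$, and also $\|h\|_2^2\le1/\sigma$. So Lemma \ref{spectral}, applied in $V_t$, gives
\[
\E[\mu_{V_{t-1}}(\mathcal B)\mid V_t]=\langle h,\mathcal T\mathcal B\rangle\le b+\rho^2\sqrt{b/\sigma}\le b+\frac{4y}{kt^2}\sqrt{b/\sigma}.
\]
By Jensen's inequality, the square root of the expected density of $\mathcal B$ grows by at most $2y/(kt^2\sqrt\sigma)$ in this step. Summing over the steps, for $t<s$ and $y\le kt/2$ we get
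\begin{equation}\label{track}
\sqrt{\E[\mu_{V_t}(\mathcal B)\mid V_s]}\le\sqrt{\mu_{V_s}(\mathcal B)}+\frac{2y}{kt\sqrt\sigma}.
\end{equation}
This holds whether or not the process is stopped early.

Divide the process into stages, where a stage that begins at time $s$ ends at time $\max\{t_0,\lceil s/2\rceil\}$. For this stage put $y=k\lceil\sqrt s\,\rceil$ and $\gamma=s^{-1/8}$, and let $\mathcal B_s$ be the family of $y$-subsets of $V_s$ that are not $\gamma$-close to $V_s$. We stop the process as soon as
\[
\mu_{V_t}(\mathcal B_s)>\gamma y/|V_s| .
\]
If this has not happened, then for every $v\in V_t$, a random $y$-subset $Y$ of $V_t$ containing $v$ lies in $\mathcal B_s$ with probability at most $\gamma$. Averaging $\mu_Y(H|v)$ over these sets gives $|\mu_{V_t}(H|v)-\mu_{V_s}(H|v)|\le2\gamma$. Summing the same probability bound over $v\in W\cap V_t$ gives
\[
\omega(V_t)=\E\,\omega(Y)\le\omega(V_s)+\gamma+\gamma\,\omega(V_t),
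\]
where now $Y$ is a random $y$-subset of $V_t$. As $\omega(V_s)\le2$, the set $V_t$ is $4\gamma$-close to $V_s$. The errors of all stages add up to $O(t_0^{-1/8})$. Hence $V_t$ is $\sigma$-close to $V$ until the process is stopped, and every step is well defined.

By (\ref{close}) we have $\mu_{V_s}(\mathcal B_s)\le1/s$. By (\ref{track}), the expected density of $\mathcal B_s$ at the end of the stage is at most $C/(\sigma s)$. Since $\gamma y/|V_s|\ge s^{-5/8}/2$, the process is stopped during this stage with probability at most $C\sigma^{-1}s^{-3/8}$. So it is ever stopped with probability at most $C\sigma^{-1}t_0^{-3/8}<1/4$.

Finally, apply (\ref{track}) to $\mathcal A$ over the whole process, with $y=k$. The expected density of $\mathcal A$ in the last set is at most $9/(\sigma t_0^2)$. Choose $t_0$ disjoint $k$-subsets $T_1,\dots,T_{t_0}$ of the last set at random. One of them lies in $\mathcal A$ with probability at most $9/(\sigma t_0)<1/4$. Thus there is an outcome in which the process is not stopped and no $T_i$ lies in $\mathcal A$. The sampled edges, together with a perfect matching of $H[X\cup T_1\cup\dots\cup T_{t_0}]$, leave fewer than $k$ vertices uncovered. \qed

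\section{Extremal Case}\label{sec:ext}

We need one estimate for sparse families.

\begin{lemma}\label{sparse}
Let $q\le k$, $m\ge4$ and $|U|\ge km/2$. Let $f:\binom Uq\to[0,1]$ satisfy $\mu(f|u)\le\zeta\le1$ for all $u\in U$. For a random $k$-subset $A$ of $U$ and $x>0$,
\[
\PP\big(|\mu_{U\setminus A}(f)-\mu(f)|>x/m\big)\le C(\zeta^{1/4}+m^{-2})\mu(f)/x^2 .
\]
\end{lemma}

\pf Put $\alpha=\mu(f)\le\zeta$. In (\ref{level1}) we have $|\ell|\le\zeta$ and $\frac q{|U|}\sum\ell(u)^2\le\alpha$, so $\|f_1\|_4^4\le C(\alpha^2+\zeta^2\alpha)\le C\zeta\alpha$. By H\"older's inequality,
$\|f_1\|_2^2=\langle f,f_1\rangle\le\alpha^{3/4}\|f_1\|_4\le C\zeta^{1/4}\alpha$.
Lemma \ref{spectral}, with $\rho\le4/m$, shows that $\mu_{U\setminus A}(f)$ has variance at most $\rho^2\|f_1\|_2^2+\rho^4\alpha$. Now apply Chebyshev's inequality. \qed

\noindent\textbf{Proof of Lemma \ref{ext}.}
Choose constants $1/k_1\ll\eps\ll\zeta\ll\beta\ll1$. Consider a partition $V=R\cup U$ with $|R|=m-r$ and $0\le r\le\eps m$. For $x\in R$ let $G_x$ be the link of $x$ restricted to $U$. For $S\in\binom U{k-1}$ let $F(S)$ be the proportion of $x\in R$ with $S\notin G_x$. Since $k$ and $m$ are large,
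\begin{equation}\label{binom}
\binom{|U|-1}{k-1}\ge\frac13\binom{n-1}{k-1},\qquad|R|\binom{|U|-1}{k-2}\ge\frac12\binom{|U|-1}{k-1}.
\end{equation}
By (\ref{deg}), each $u\in U$ lies in fewer than $\binom{n-m}{k-1}=\binom{|U|-r}{k-1}$ non-edges. Counting those with at most one vertex in $R$ gives
\[
1-\mu_U(H|u)+\tfrac12\mu_U(F|u)<\binom{|U|-r}{k-1}\Big/\binom{|U|-1}{k-1}.
\]
The right side is at most $1+2/m$ if $r=0$, and at most $(1-\frac{k-1}{|U|})^{r-1}\le1-\frac{r-1}{2m}$ if $r\ge1$. Hence
\begin{equation}\label{star}
\mu_U(H|u)>\tfrac12\mu_U(F|u)+\begin{cases}-2/m&\text{if }r=0,\\ (r-1)/(2m)&\text{if }r\ge1.\end{cases}
\end{equation}

\begin{cla}\label{c6}
There is such a partition, with $R$ the disjoint union of sets $W$ and $B$ and $|B|\le\sqrt\eps\,m$, for which
\begin{itemize}
\item[(i)] $\mu_U(G_x)\ge1-3\eps$ for $x\in W$, and $\mu_U(G_x)\ge\zeta/2$ for $x\in B$;
\item[(ii)] $\mu_U(F|u)\le5\zeta$ for all $u\in U$;
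\item[(iii)] if $r\ge1$, then $\mu_U(H|u)\le2\zeta$ for all $u\in U$.
\end{itemize}
\end{cla}

\pf Let $W_0$ be a set of $m-r_0$ vertices of relative degree at least $1-\eps$, where $0\le r_0\le\eps m$. Let $U_0=V\setminus W_0$, and let $F_0$ be the function $F$ of this partition. By (\ref{binom}), $\mu_{U_0}(F_0)\le3\eps$. So by (\ref{level1}), at most $\sqrt\eps\,m$ vertices $u\in U_0$ have $\mu_{U_0}(F_0|u)\ge4\zeta$. Put them into $B$. By (\ref{star}), each of them satisfies $\mu_{U_0}(H|u)\ge\zeta$. Add further vertices $u\in U_0$ with $\mu_{U_0}(H|u)\ge\zeta$ to $B$, until $|B|\ge r_0$ or no such vertex is left. Choose $W\subseteq W_0$ of size $\min\{|W_0|,m-|B|\}$, and put $R=W\cup B$ and $U=V\setminus R$. Then $0\le r\le r_0$.

The sets $U$ and $U_0$ differ in at most $2\sqrt\eps\,m$ vertices, as do $R$ and $W_0$. A random set of at most $k$ vertices of $U$ or $U_0$ contains one of these vertices with probability $O(\sqrt\eps)$. So passing from one partition to the other changes the averages in question by $O(\sqrt\eps)$. This gives (i) for $x\in B$, and (ii) for $u\in U_0$. Statement (i) for $x\in W$ and statement (ii) for $u\in W_0\setminus W$ follow from (\ref{binom}), since these vertices lie in at most $\eps\binom{n-1}{k-1}$ non-edges. If $r\ge1$, then $W=W_0$ and every $u\in U$ has $\mu_{U_0}(H|u)<\zeta$, which gives (iii). \qed

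Note that $|U|\ge(k-1)|R|+kr$. We shall find $r$ edges inside $U$ and one edge through each vertex of $R$, all disjoint. Put $\alpha=\mu_U(H)$. If $r\ge1$, averaging (\ref{star}) gives
\begin{equation}\label{alpha}
\alpha>\tfrac12\mu_U(F)+\frac{r-1}{2m}.
\end{equation}

First suppose that $r=1$ and $\mu_U(F)\le m^{-2}$. Then $\mu_U(F|u)\le\frac{|U|}{k-1}\mu_U(F)\le2/m$ for all $u$. By Lemma \ref{sparse}, the $k$-sets $A$ with $\mu_{U\setminus A}(F)>2\eps/m$ have density at most $\mu_U(F)/2<\alpha$. So some edge $A\subseteq U$ has $\mu_{U\setminus A}(F)\le2\eps/m$. This implies $\mu_{U\setminus A}(G_x)\ge1-2\eps$ for all $x\in R$, and $\mu_{U\setminus A}(F|u)\le4\eps$ for all $u\in U\setminus A$. We put $A$ into the matching and replace $U$ by $U\setminus A$ and $r$ by $0$. Statements (i) and (ii) of Claim \ref{c6} and the bound on $|U|$ still hold.

We may therefore assume that $r=0$, or $r=1$ and $\alpha\ge m^{-2}/2$, or $r\ge2$ and $\alpha\ge r/(4m)$. In each case
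\begin{equation}\label{cost}
(\alpha/4)^r(\zeta/4)^{|B|}\ge\exp(-\eps^{1/3}m).
\end{equation}

Let $G$ be the $(k-1)$-graph on $U$ whose edges are the sets $S$ with $F(S)\le\beta/4$. By Claim \ref{c6}(ii), its relative degrees are at least $1-20\zeta/\beta\ge0.95$. Call $Y\subseteq U$ \emph{good} if $\mu_Y(G|u)\ge0.9$ for all $u\in Y$ and $\mu_Y(G_x)\ge0.9$ for all $x\in W$. Call a good set \emph{very good} if, in addition, $\mu_Y(G_x)\ge\zeta/4$ for all $x\in B$ and, when $r\ge1$, $\mu_Y(H|u)\le3\zeta$ for all $u\in Y$. By Lemma \ref{sample}, there is an absolute constant $c_0>0$ such that a random subset of $U$ of any given size at least $|U|/2$ fails to be good with probability at most $e^{-c_0m}$, and fails to be very good with probability at most $e^{-c_0\zeta^2m}$.

Put $q=\lceil\beta m\rceil$. Starting with $Y=U$, we delete sets from $Y$ in three rounds. Each set is chosen uniformly among the permitted subsets of the current $Y$.
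\begin{enumerate}
\item Delete $r$ edges $A$ of $H$ in turn, each satisfying $\mu_{Y\setminus A}(H)\ge\mu_Y(H)-1/(8m)$.
\item For each $x\in B$ in turn, delete a member of $G_x$.
\item Delete $q$ edges of $G$ in turn.
\end{enumerate}
We abort if $Y$ is not very good before a step of the first two rounds, or is not good before a step of the third round or at the end. Throughout, $|Y|\ge0.9km$.

Before each step of the first round, $\mu_Y(H)\ge\alpha-(r-1)/(8m)\ge\alpha/2$ by (\ref{alpha}). By Lemma \ref{sparse}, with $3\zeta$ in place of $\zeta$ and $x=1/8$, at least half of the edges of $H[Y]$ are permitted. So the permitted sets have density at least $\alpha/4$, $\zeta/4$ and $0.9$ in the three rounds, respectively.

Compare this process with the one that deletes unrestricted random sets of the same sizes, in which $Y$ is always uniform. By (\ref{cost}), the probability of any sequence of choices is larger by a factor of at most $\exp(\eps^{1/3}m)$ during the first two rounds, and at most $\exp(\eps^{1/3}m)\,0.9^{-q}$ overall. Hence we abort with probability at most
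\[
m\exp(\eps^{1/3}m)\big(e^{-c_0\zeta^2m}+0.9^{-q}e^{-c_0m}\big)<1/4 .
\]
For a fixed $w\in W$, each set chosen in the third round lies outside $G_w$ with conditional probability at most $1/9$. So at least $q/2$ of them do so with probability at most $2^q9^{-q/2}<1/(4m)$. We can therefore fix an outcome in which we do not abort and every $G_w$, $w\in W$, contains at least $q/2$ of the sets from the third round.

The final set $Y$ is good and $|Y|\ge(k-1)(|W|-q)$. By Lemma \ref{nonext}(b), the $(k-1)$-graph $G[Y]$ has a matching of size $|W|-q$. Together with the third round, this gives a matching $M$ of size $|W|$ in $G$. Join $w\in W$ to $S\in M$ if $S\in G_w$. Every $w$ has at least $q/2$ neighbours, and every $S$ has at most $\beta m/4<q/2$ non-neighbours. So Hall's condition holds, and we can match $W$ with $M$. With the first two rounds, we have found $r+|B|+|W|$ disjoint edges of $H$, as required. \qed

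\section{Proof of Theorem \ref{main}}\label{sec:proof}

For bounded $k$ we use two known results. The first is the minimum degree case of \cite[Lemma 5.1]{GKLY}, and the second is a special case of \cite[Lemma 2.3]{LYY}.

\begin{lemma}[Guo, Kan, Lu and Yuan, \cite{GKLY}]\label{gkly}
For $k\ge3$ and $\eta>0$ there is $\delta>0$ such that the following holds for all large $m$ and $n=km$. If an $n$-vertex $k$-graph $H$ has $\delta_1(H)\ge\binom{n-1}{k-1}-\binom{n-m}{k-1}-\delta n^{k-1}$ and no perfect matching, then some set of $n-m+1$ vertices spans at most $\eta n^k$ edges.
\end{lemma}

\begin{lemma}[Lu, Yu and Yuan, \cite{LYY}]\label{lyy}
For $k\ge3$ there is $\eps_k>0$ such that the following holds for all large $n$ and $m=\lfloor n/k\rfloor$. Let $H$ be an $n$-vertex $k$-graph satisfying $(\ref{deg})$, and let $W$ be a set of $m-1$ vertices. If at most $\eps_kn^k$ non-edges meet both $W$ and its complement, then $\nu(H)\ge m$.
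\end{lemma}

\noindent\textbf{Proof of Theorem \ref{main}.}
As in \cite{GLJ}, add $r=\lfloor(n-km)/(k-1)\rfloor$ new vertices, and make every $k$-set containing a new vertex an edge. Replace $n$ and $m$ by $n+r$ and $m+r$. Condition (\ref{deg}) says that each vertex lies in fewer than $\binom{n-m}{k-1}$ non-edges, so it is preserved. At most $r$ edges of any matching contain new vertices. Hence we may assume that $km\le n<k(m+1)$, and so $m\ge C_0-1$.

Take $\eps$ and $k_1$ from Lemma \ref{ext}, take $\eta$ from Lemma \ref{nonext}, and choose $k_0$ large in terms of these constants. If $k,m\ge k_0$, then
\[
\binom{n-m}{k-1}\Big/\binom{n-1}{k-1}\le\exp\Big(-\frac{(k-1)(m-1)}{k(m+1)}\Big)\le\frac1e+\eta .
\]
So all relative degrees are at least $1-1/e-\eta$, and Lemma \ref{nonext}(a) or Lemma \ref{ext} gives $\nu(H)\ge m$.

Only the finitely many values $3\le k<k_0$ remain, and for these we may take $n$ as large as we like by increasing $C_0$. Deleting $n-km<k$ vertices changes degrees by $O_k(n^{k-2})$. If the remaining $k$-graph has no perfect matching, then Lemma \ref{gkly} gives a set $W$ of $m-1$ vertices such that $U=V(H)\setminus W$ spans at most $\eps_kn^k/k$ edges of $H$. Each $u\in U$ lies in fewer than $\binom{|U|-1}{k-1}$ non-edges. So the number of non-edges through $u$ that meet $W$ is less than the degree of $u$ in $H[U]$. Summing over $u$, at most $\eps_kn^k$ non-edges meet both $U$ and $W$, and Lemma \ref{lyy} gives $\nu(H)\ge m$. \qed

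\noindent\textbf{Proof of Corollary \ref{emc}.}
Add a new vertex $x$, and let $H$ consist of all $(k+1)$-sets that contain an edge of $G$. Then $\nu(H)\le s$. Given a vertex $v$, send an edge $A$ of $G$ to $A\cup\{v\}$ if $v\notin A$, and to $A\cup\{x\}$ otherwise. This is an injection into the edges of $H$ through $v$, so $\delta_1(H)\ge e(G)$. Since $n+1\ge(k+1)(s+1)\ge C_0(k+1)$, Theorem \ref{main} with $m=s+1$ gives $\delta_1(H)\le\binom nk-\binom{n-s}k$. \qed

\end{document}
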